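# Curved insulating cracks are determined by finitely many boundary measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alessandrini asked whether finitely many boundary currents determine an insulating crack in a three-dimensional conductor. This was known for planar cracks. We prove that, in every dimension $n\ge3$, one fixed pair of smooth currents determines every finite union of disjoint, arbitrarily curved discs, and more generally every Lipschitz system of cracks and cavities without handles. The number two is optimal. The same pair determines connected real-analytic cracks of any topology. For Lipschitz cracks of arbitrary topology, finitely many currents suffice, and their number depends only on lower bounds for the width of the handles and the distance to the boundary.

## 1. Introduction

### The problem and previous results

Let $K$ be a perfectly insulating smooth orientable surface, bounded by a simple closed curve, inside a conductor $\Omega\subset\mathbb R^3$. The *insulating crack problem* [1, Problem 4.1] asks for finitely many boundary currents whose boundary voltages determine $K$. To our knowledge, the best previous results are these.

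- In the plane, two currents are necessary and sufficient (Friedman–Vogelius [10]; for several cracks, Alessandrini–Diaz Valenzuela [2] and Kim–Seo [15]).
- In $\mathbb R^3$, a **planar** insulating crack is determined by three currents (Kubo [17]), and in fact by two (Alessandrini–DiBenedetto [3]). The paper [3] also treats curved perfectly *conducting* cracks.
- Curved insulating cracks are determined by **infinitely many** measurements (Eller [8]). Garde and Vogelius [11] reconstruct Lipschitz cracks from the local Neumann-to-Dirichlet map.

Related results with finitely many measurements cover polyhedral scatterers (see Rondi [20]), piecewise polynomial conductivities (Harrach [13]), and finite-dimensional model classes (Alberti–Sanna–Santacesaria [5]). None of them applies to general curved cracks.

### Setting

Let $n\ge3$, and let $\Omega\subset\mathbb R^n$ be a bounded domain with connected $C^\infty$ boundary and outer normal $\nu$. Put $d=\operatorname{dist}(\cdot,\partial\Omega)$. The known conductivity $A\in C^\infty(\overline\Omega)$ is symmetric, positive definite, and real-analytic in $\Omega$. Write $L=\operatorname{div}A\nabla$ and $\partial_Av=A\nabla v\cdot\nu$. **All homology has coefficients in $\mathbb Z_2$.**

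Voltages are measured on an arbitrary nonempty open set $\Gamma_0\subset\partial\Omega$. Currents are applied on a nonempty connected open set $\Gamma\subset\partial\Omega$ such that $H_1(\Gamma)\to H_1(\overline\Omega)$ is onto. Any patch will do if $\Omega$ is simply connected, and $\Gamma=\partial\Omega$ always works by Mayer–Vietoris. The currents form the Fréchet space
$$\mathcal E=\Big\{g\in C^\infty(\partial\Omega):\ g=0\text{ off }\Gamma,\ \int_{\partial\Omega}g=0\Big\}.$$

A *chart* is a set $C=\{|x'|<r,\ |t|<r\}\Subset\Omega$, where $t=x_n-\phi(x')$ in some Cartesian coordinates and $\phi$ is Lipschitz. Put $C^+=C\cap\{t>0\}$.

**Definition.** A *defect* is a compact, possibly empty, set $K\subset\Omega$ such that $M=\Omega\setminus K$ is connected and, for some compact $E\subset\partial K$ of zero Newtonian capacity:

- $K\setminus E$ is dense in $K$;
- each point of $\partial K\setminus E$ lies in a chart in which $K=\{t=0\}$ (a *crack point*) or $K=\{t\le0\}$ (a *cavity point*).

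Compact sets of finite $\mathcal H^{n-2}$ measure have zero capacity [9, §4.7]. Thus edges, branching curves and cusps are allowed.

Let $V(M)=\{v\in H^1_{\rm loc}(M):\nabla v\in L^2(M)\}$. The *potential* of $g\in\mathcal E$ is the function $u\in V(M)$, unique up to a constant, such that
$$\int_MA\nabla u\cdot\nabla v=\int_{\partial\Omega}gv\qquad\text{for all }v\in V(M).\tag{1}$$
It is analytic in $M$ and smooth up to $\partial\Omega$. For $K=\emptyset$ we denote it by $v_g$, normalized to have mean zero. Defects $K,K'$ have the *same data* for $g_1,\dots,g_N$ if each difference $u_j-u_j'$ of the corresponding potentials is constant on $\Gamma_0$.

Mayer–Vietoris and Alexander duality give natural isomorphisms
$$H_1(M)\cong H_1(\Omega)\oplus H_1(\mathbb R^n\setminus K),\qquad H_1(\mathbb R^n\setminus K)\cong\check H^{n-2}(K).\tag{2}$$
Call $K$ *handle-free* if $H_1(\mathbb R^n\setminus K)=0$. This includes every defect with finitely many components, all contractible.

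If $\operatorname{dist}(K,\partial\Omega)>\delta$, let $M_\delta(K)$ be the component of $\{x\in\overline\Omega:\operatorname{dist}(x,K)>\delta\}$ containing $\partial\Omega$. Write $K\in\mathcal K_\delta$ if, in addition, $H_1(M_\delta(K))\to H_1(\overline\Omega\setminus K)$ is onto. Informally, a ball of radius $\delta$ can pass through every handle. No bound on Lipschitz constants or on the number of components is imposed. A defect with $\dim H_1(M)<\infty$ belongs to $\mathcal K_\delta$ for all small $\delta$.

### Results

**Theorem 1.** *There is a residual set $\mathcal G\subset\mathcal E\times\mathcal E$, depending only on $\Omega,A,\Gamma$, with the following property. Let $(g_1,g_2)\in\mathcal G$, and let the defects $K,K'$ have the same data for $g_1,g_2$. Then $K=K'$ in each of these cases:*

*(a) both are handle-free;*

*(b) both are compact connected $C^1$ hypersurfaces with nonempty boundary and real-analytic interior.*

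*No single current has either property.*

**Theorem 2.** *Extend $(g_1,g_2)\in\mathcal G$ to any sequence $(g_j)$ with dense span in $\mathcal E$. For every $\delta>0$ there is $N(\delta)$ such that two defects in $\mathcal K_\delta$ with the same data for $g_1,\dots,g_{N(\delta)}$ coincide.*

For the surfaces of Alessandrini's problem, no a priori bound on the competitor is needed. Let $n=3$, and let $\mathcal S$ be the class of compact connected embedded $C^1$ surfaces in $\Omega$ with exactly one boundary curve.

**Corollary 3.** *Every $K\in\mathcal S$ is determined among all members of $\mathcal S$ by the first $N$ currents of this fixed sequence. One may take $N=2$ if $K$ is a disc, and $N=N(\delta)$ if $K\in\mathcal K_\delta$.*

With point electrodes, the currents can be given explicitly.

**Theorem 4.** *Let $A=I$ and $H_1(\Omega)=0$. Let $P\ne P'$ be points of $\partial\Omega\setminus\Gamma_0$, and let $\tau_1,\dots,\tau_{n-1}$ be an orthonormal basis of $T_P\partial\Omega$. Then the $n$ currents*
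$$\partial_{\tau_1}\delta_P,\ \dots,\ \partial_{\tau_{n-1}}\delta_P,\quad\delta_P-\delta_{P'}$$
*distinguish any two handle-free defects.*

We do not prove that a single $N$, independent of $\delta$, works for all non-analytic surfaces of positive genus.

### Method

We start from the uniqueness argument of Beretta, Cerutti and Pierotti for planar cavities [6], which has its roots in Schiffer's argument for obstacles. A region with no sources and with insulated boundary carries no energy, and this contradicts unique continuation. Singular points of the region are cut off using boundedness of the potential.

Two different cracks need not enclose any region, so our main task is to construct one. A piece of crack invisible to the data is tangent to all the current fields, and hence to their Lie brackets. We extend it to a closed analytic hypersurface of $M$, possibly singular, which is still insulating. A parity argument in the spirit of Borel–Haefliger [7] shows that this hypersurface separates $M$. For suitable currents all the sources lie on one side, and the energy argument applies to the other.

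Besides Schauder theory and uniqueness for the Cauchy problem [4], we use the following theorem of Jerison–Kenig [14], extended to variable coefficients by Mitrea–Taylor [18].

**(N)** *Let $D\Subset\Omega$ be a Lipschitz domain. Let $w\in H^1(D)$ solve $Lw=0$ with weak conormal derivative $h\in L^2(\partial D)$. Then the nontangential maximal function of $\nabla w$ is in $L^2(\partial D)$. For almost every $x\in\partial D$, $A\nabla w(y)\cdot\nu(x)\to h(x)$ as $y\to x$ nontangentially.*

## 2. The energy argument

The region we shall construct may meet $K$ very irregularly. We therefore prove the energy lemma for arbitrary Borel sets.

**Lemma 5.** *Let $u$ be the potential of $g\not\equiv0$, and put $J=A\nabla u$. Let $\chi:M\to\{0,1\}$ be Borel, with $\operatorname{div}(\chi J)=0$ in $\mathcal D'(M)$. Suppose that $\chi$ vanishes near every $p\in\partial\Omega$ with $g(p)\neq0$. Then $\chi=0$ almost everywhere.*

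*Proof.* **Step 1: flux near $K$.** Let $C$ be a chart at a crack or cavity point, and let $r'<r$. We claim that
$$\int_{|x'|<r'}|J\cdot\nabla t|\,(x',\phi(x')+s)\,dx'\to0\qquad(s\downarrow0).\tag{3}$$
Choose $\eta\in C_c^\infty(C)$ equal to $1$ near $\{|x'|\le r',\ t=0\}$. On the Lipschitz domain $C^+$ we have $u\in H^1$. By (1), $L(\eta u)=f\in L^2(C^+)$, and $\eta u$ has conormal derivative $uA\nabla\eta\cdot\nu\in L^2(\partial C^+)$.

Take $z\in H^2(\Omega)$ with $Lz=f1_{C^+}$. Since $\nabla z\in H^1$, its traces on the graphs $\{t=s\}$ converge in $L^2$ to its trace on $\{t=0\}$. Theorem (N) applies to $\eta u-z$. By dominated convergence, the conormal derivatives of $\eta u-z$ on these graphs also converge in $L^2$ to their boundary value. The two limits add up to $uA\nabla\eta\cdot\nu$, which is zero for $|x'|<r'$. This proves (3). The same argument applies on the other side of a crack.

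**Step 2: flux near $\partial\Omega$.** We have
$$\int_{\partial\Omega}\big(\chi|J\cdot\nabla d|\big)(p-s\nu(p))\,dS(p)\to0\qquad(s\downarrow0).\tag{4}$$
Indeed, the integrand is bounded. It tends to zero if $g(p)=0$, and it vanishes for small $s$ if $g(p)\ne0$.

**Step 3: testing.** We show that $I(v):=\int_M\chi J\cdot\nabla v$ vanishes for every bounded $v\in V(M)$. If $v$ has compact support in $M$, this follows by mollification.

Suppose next that $v$ vanishes near $E$. A partition of unity reduces us to a function supported in a compact part of a chart, on one side of the graph, or in a thin collar of $\partial\Omega$. In the latter case put $t=d$. Let $\theta_\varepsilon=\min\{1,(t/\varepsilon-1)_+\}$. Since $I(\theta_\varepsilon v)=0$,
$$|I(v)|\le o(1)+\frac{\|v\|_\infty}{\varepsilon}\int_{\operatorname{supp}v\,\cap\{\varepsilon<t<2\varepsilon\}}\chi\,|J\cdot\nabla t|.$$
The right side tends to zero by (3) or (4).

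Since $E$ has zero capacity, there are Lipschitz functions $0\le\zeta_k\le1$, equal to $1$ near $E$, which tend to zero in $H^1(\Omega)$ and almost everywhere. For any bounded $v\in V(M)$ we get $I(v)=\lim I((1-\zeta_k)v)=0$.

Now take $v=\arctan u$:
$$\int_M\chi\,\frac{A\nabla u\cdot\nabla u}{1+u^2}=0.$$
As $u$ is analytic and nonconstant on the connected set $M$, we have $\nabla u\ne0$ almost everywhere. ∎

From now on $g_1\not\equiv0$, and $J_j=A\nabla u_j$ denotes the current field of $g_j$ for the defect $K$. A *hidden surface* is a graph $S=\{t=0\}$ in a chart $C\subset M$ such that $\operatorname{div}(1_{C^+}J_j)=0$ in $C$ for $j=1,\dots,N$.

**Lemma 6.** *If $K,K'$ have the same data, then each $u_j-u_j'$ is constant on $M\cap M'$. If moreover $K'\not\subset K$, then $M$ contains a hidden surface.*

*Proof.* Let $G$ be the component of $M\cap M'$ adjacent to $\partial\Omega$. By unique continuation, each $u_j-u_j'$ is constant on $G$.

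Let $\varphi\in C_c^\infty(M)$. Near each point of $M'$, the function $1_G\varphi$ equals either $\varphi$ or $0$, so it belongs to $V(M')$. Equation (1) for $K'$ gives $\int_GJ_1\cdot\nabla\varphi=0$. Thus Lemma 5 applies to $\chi=1_{M\setminus G}$, and $|M\setminus G|=0$. It follows that $G=M\cap M'$ and $|K'\setminus K|=0$.

If $K'\setminus K$ is nonempty, it contains a point outside the exceptional set $E'$ of $K'$. Since $|K'\setminus K|=0$, this is a crack point. Choose a chart $C\subset M$ around it. Testing (1) for $K'$ with $1_{C^+}\varphi$, for $\varphi\in C_c^\infty(C)$, shows that $K'\cap C$ is a hidden surface. ∎

## 3. Closing up a hidden surface

Let $\mathfrak g$ be the Lie algebra of vector fields generated by $J_1,\dots,J_N$. Let $R\subset M$ be the open set on which $\mathfrak g$ spans $\mathbb R^n$, that is, on which Hörmander's bracket condition holds. We write $Yf=Y\cdot\nabla f$.

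**Lemma 7.** *Suppose that $R\neq\emptyset$ and that $M$ contains a hidden surface $S$. Then there are a cover of $M$ by balls $U_\alpha\subset M$ and analytic functions $f_\alpha\not\equiv0$ on $U_\alpha$ such that:*

1. *$f_\alpha=e_{\alpha\beta}f_\beta$ on overlaps, with $e_{\alpha\beta}$ analytic and nowhere zero;*
2. *$J_jf_\alpha=c_{j\alpha}f_\alpha$ for every $j$, with $c_{j\alpha}$ analytic;*
3. *some $f_\alpha$ changes sign.*

*Proof.* **Step 1: an analytic equation for $S$.** Put $h=1_{C^+}$. Since $\operatorname{div}J_j=0$, we have $J_jh=0$ in $\mathcal D'(C)$. Hence $Yh=0$ for all $Y\in\mathfrak g$. So every $Y\in\mathfrak g$ is tangent to $S$ almost everywhere.

Choose $Y_1,\dots,Y_n\in\mathfrak g$ independent at some point. The analytic function $F_0=\det(Y_1,\dots,Y_n)$ is not identically zero on $M$, and it vanishes on $S$. Let $k\ge1$ be the least order of a partial derivative of $F_0$ that does not vanish identically on $S$. Then some derivative $F$ of order $k-1$ vanishes on $S$ and has $\nabla F(x_0)\ne0$ at some $x_0\in S$.

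The function $F$ is analytic on all of $M$. By invariance of domain, $S$ coincides near $x_0$ with the hypersurface $\{F=0\}$. The fields $J_j$ are tangent to it, so $F$ divides each $J_jF$ near $x_0$.

**Step 2: the invariant factors of $F$.** The ring $\mathcal O_x$ of real-analytic germs at $x\in M$ is a unique factorization domain, and the germ of $F$ is nonzero. Call a prime $p\in\mathcal O_x$ *invariant* if $p\mid J_jp$ for all $j$. Let $f_x$ be the product of the distinct invariant prime factors of $F$, each taken once. It is defined up to a unit, and the empty product is $1$. We claim that
$$f_x=\frac{\gcd(F,J_1F,\dots,J_NF)}{\gcd(F,\partial_1F,\dots,\partial_nF)}.\tag{5}$$
Write $F=p^mq$ with $m\geq1$ and $p\nmid q$. For any analytic vector field $Y$,
$$YF=p^{m-1}(m\,q\,Yp+p\,Yq).$$
Thus $p^{m-1}\mid YF$ always, and $p^m\mid YF$ exactly when $p\mid Yp$. A prime cannot divide all its first derivatives, since one of them vanishes to lower order. So $p$ has exponent $m-1$ in the denominator of (5). In the numerator its exponent is $m$ if $p$ is invariant and $m-1$ otherwise. This proves (5).

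**Step 3: compatibility.** Two relatively prime germs remain relatively prime at all nearby points. See [12, Ch. 0, §1]; the proof, by Weierstrass preparation and resultants, also works over $\mathbb R$. The same holds for finitely many germs $h_1\neq0,h_2,\dots,h_l$ with no common factor, because a generic real linear combination of $h_2,\dots,h_l$ is relatively prime to $h_1$.

Consequently a representative of a greatest common divisor at $x$ is a greatest common divisor at every nearby point. By (5), a representative of $f_x$ on a small ball represents $f_y$, up to a unit, at every point $y$ of that ball. These representatives satisfy property 1. After shrinking the balls, property 2 follows from the Leibniz rule. At $x_0$ the germ $F$ is itself an invariant prime, which gives property 3. ∎

Call $K$ *saturated* for $g_1,\dots,g_N$ if every defect with the same data is contained in $K$. Two saturated defects with the same data are equal.

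**Proposition 8.** *The defect $K$ is saturated if the following conditions hold.*

*(i) There is a connected open set $W\subset R$ such that every $p\in\partial\Omega$ with $g_1(p)\ne0$ has a neighbourhood $U$ with $U\cap\Omega\subset W$.*

*(ii) The map $H_1(R)\to H_1(M)$ is onto.*

*Proof.* Otherwise Lemmas 6 and 7 provide functions $f_\alpha$.

These functions have no zeros in $R$. Indeed, property 2 passes to brackets, so $f_\alpha\mid Yf_\alpha$ for every $Y\in\mathfrak g$. Near a point of $R$, each $\partial_i$ is an analytic combination of fields in $\mathfrak g$. Hence $f_\alpha\mid\partial_if_\alpha$ there for all $i$, which is impossible at a zero of $f_\alpha$.

The signs of the $e_{\alpha\beta}$ form a Čech cocycle. It defines a class in $H^1(M;\mathbb Z_2)=\operatorname{Hom}(H_1(M),\mathbb Z_2)$. On $R$ this cocycle is the coboundary of $(\operatorname{sign}f_\alpha)$, so the class is zero by (ii). After changing the signs of some $f_\alpha$, we may therefore assume that all $e_{\alpha\beta}>0$.

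The open sets $M^\pm=\bigcup_\alpha\{\pm f_\alpha>0\}$ are now disjoint, and both are nonempty by property 3. The connected set $W$ lies in one of them, say $M^+$.

On $U_\alpha$, with $f=f_\alpha$, property 2 gives
$$\operatorname{div}\Big(\frac{f}{\sqrt{f^2+\varepsilon^2}}\,J_1\Big)=\frac{c_{1\alpha}\,\varepsilon^2f}{(f^2+\varepsilon^2)^{3/2}}.$$
The right side is bounded by $|c_{1\alpha}|$ and tends to zero pointwise. Since $\{f=0\}$ is a null set and $\operatorname{div}J_1=0$, we obtain $\operatorname{div}(1_{M^-}J_1)=0$ in $M$. By (i), Lemma 5 applies and gives $|M^-|=0$. This is a contradiction. ∎

## 4. Currents that work for all defects

Near $\partial\Omega$, the perturbations caused by all possible defects lie in countably many compact families of smooth functions. We use rapidly oscillating solutions, like those used in boundary determination for the Calderón problem, to dominate each family.

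**Proposition 9.** *There is a residual set $\mathcal G\subset\mathcal E^2$ such that every $(g_1,g_2)\in\mathcal G$ has these properties.*

*(a) $g_1\not\equiv0$, and $0$ is a regular value of $(g_1,g_2):\Gamma\to\mathbb R^2$.*

*(b) For every defect, the Lie algebra generated by $J_1,J_2$ spans $\mathbb R^n$ at every point of $\Gamma^*=\{p\in\Gamma:(g_1(p),g_2(p))\neq0\}$.*

*Proof.* Cover $\Gamma$ by countably many small closed discs contained in $\Gamma$. Transversality to $0$ on one disc is an open condition. It is dense by Sard's theorem, since we may add to $g_1,g_2$ small multiples of an element of $\mathcal E$ that equals $1$ near the disc. The condition $g_1\not\equiv0$ is also open and dense. So (a) holds on a residual set. We turn to (b).

**Step 1: phases.** Fix $(p_0,\xi_0)\in\Gamma\times S^{n-1}$. Choose a vector $e\ne0$ with $Ae\cdot\nabla d=0$ at $p_0$. If $A\xi_0\cdot\nabla d=0$ at $p_0$, take $e=\xi_0$. Near $p_0$ define
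$$\psi=e\cdot x-d\,\frac{Ae\cdot\nabla d}{A\nabla d\cdot\nabla d},\qquad \kappa=\Big(\frac{A\nabla\psi\cdot\nabla\psi}{A\nabla d\cdot\nabla d}\Big)^{1/2}>0,\qquad\Phi=i\psi-\kappa d.$$
On $\partial\Omega$ we have $A\nabla\psi\cdot\nabla d=0$ and $\nabla\Phi=i\nabla\psi-\kappa\nabla d$. Hence, with the bilinear dot product,
$$A\nabla\Phi\cdot\nabla\Phi=0\quad\text{on }\partial\Omega.\tag{6}$$
Also $A\xi_0\cdot\nabla\Phi\ne0$ at $p_0$.

Take a smooth cutoff $\eta$, equal to $1$ near $p_0$, supported where $\Phi$ is defined, and with $\operatorname{supp}\eta\cap\partial\Omega\subset\Gamma$. Take a compact neighbourhood $Q$ of $(p_0,\xi_0)$ in $\Gamma\times S^{n-1}$ such that, for $(p,\xi)\in Q$, we have $\eta=1$ near $p$ and
$$b:=A(p)\xi\cdot\nabla\Phi(p)\ne0.$$
Fix countably many such sets $Q$ covering $\Gamma\times S^{n-1}$.

**Step 2: the exceptional sets.** For large integers $m$, let $\mathcal W_m$ be the set of smooth functions $w$ on $\{x\in\overline\Omega:d<1/m\}$ with
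$$Lw=0,\qquad \partial_Aw=0\text{ on }\partial\Omega,\qquad |w|\le m.$$
By Schauder estimates, $\mathcal W_m$ is compact for locally uniform convergence of all derivatives, up to $\partial\Omega$.

Let $B(m,Q)$ be the set of pairs $(g_1,g_2)$ for which there exist $w_1,w_2\in\mathcal W_m$ and $(p,\xi)\in Q$ such that $|g_1(p)|\ge1/m$ and
$$\Lambda_k(v_{g_2}+w_2)=0\qquad\text{for all }k\ge0.$$
Here
$$X=A\nabla(v_{g_1}+w_1),\qquad\Lambda_k(v)=\xi\cdot\big(\operatorname{ad}_X^k(A\nabla v)\big)(p),\qquad \operatorname{ad}_XY=[X,Y].$$
By compactness, $B(m,Q)$ is closed.

For any defect, $u_j-v_{g_j}\in\mathcal W_m$ when $m$ is large. So if (b) fails at a point where $g_1\neq0$, the pair belongs to some $B(m,Q)$. Points where $g_2\ne0$ are handled by exchanging the indices. It therefore suffices to show that each $B(m,Q)$ has empty interior.

**Step 3: oscillating currents.** For $\lambda\ge1$ put
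$$z_\lambda=\eta\operatorname{Re}\big(e^{\lambda\Phi}+e^{2\lambda\Phi}+ie^{3\lambda\Phi}\big).$$
By (6),
$$L(\eta e^{\lambda\Phi})=(\lambda^2d\,q_2+\lambda q_1+q_0)e^{\lambda\Phi},$$
with smooth $q_i$ independent of $\lambda$. Since $\lambda d\,e^{-\lambda\kappa d}$ is bounded on $\operatorname{supp}\eta$, we get $\|Lz_\lambda\|_{C^k(\overline\Omega)}=O(\lambda^{k+1})$ for every $k\geq0$. In particular,
$$\sigma_\lambda:=\int_{\partial\Omega}\partial_Az_\lambda=\int_\Omega Lz_\lambda=O(\lambda).$$

Fix $\rho\in C_c^\infty(\Gamma)$ with integral $1$, and put $h_\lambda=\partial_Az_\lambda-\sigma_\lambda\rho\in\mathcal E$. Then $\|h_\lambda\|_{C^k}=O(\lambda^{k+1})$. The remainder $r_\lambda=v_{h_\lambda}-z_\lambda$ satisfies $Lr_\lambda=-Lz_\lambda$ and $\partial_Ar_\lambda=-\sigma_\lambda\rho$. Schauder estimates and interpolation give, for $k\ge1$,
$$\|\nabla r_\lambda\|_{C^k}\lesssim\|Lz_\lambda\|_{C^{k-1,1/2}}+|\sigma_\lambda|=O(\lambda^{k+1/2}).\tag{7}$$

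**Step 4: the brackets.** Fix $(g_1,g_2)\in\mathcal E^2$. All estimates below are uniform over $w_1,w_2\in\mathcal W_m$ and $(p,\xi)\in Q$ with $|g_1(p)|\ge1/m$. By induction on $k$,
$$\Lambda_k(v)=D^{k+1}v(p)\,[X,\dots,X,A\xi]+O(\|v\|_{C^k}).$$
Put $\mu=X(p)\cdot\nabla\Phi(p)$ and $\theta=\lambda\psi(p)$. Since $\operatorname{Re}\mu=\kappa(p)g_1(p)$, both $\mu$ and $b$ stay in compact subsets of $\mathbb C\setminus\{0\}$. By (7), for $k\geq1$,
$$\Lambda_k(v_{h_\lambda})=\lambda^{k+1}\big(T_k+O(\lambda^{-1/2})\big),\qquad T_k=\operatorname{Re}\sum_{a=1}^3\gamma_a(a\mu)^k,\tag{8}$$
where $\gamma_1=be^{i\theta}$, $\gamma_2=2be^{2i\theta}$ and $\gamma_3=3ibe^{3i\theta}$.

For any $b,\mu\neq0$ and real $\theta$, six consecutive $T_k$ cannot all vanish:

- If $\mu\notin\mathbb R$, the six numbers $a\mu,a\bar\mu$ are distinct and nonzero. The Vandermonde determinant would force all $\gamma_a=0$.
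- If $\mu\in\mathbb R$, the same argument would force all $\gamma_a$ to be purely imaginary. This contradicts $\gamma_1\gamma_3=\frac{3i}{4}\gamma_2^2\ne0$.

By compactness in $(b,\mu,e^{i\theta})$, for each $\ell\ge2$ there is $c_\ell>0$ with $\max_{\ell\le k\le\ell+5}|T_k|\ge c_\ell$.

The numbers $\Lambda_k(v_{g_2}+w_2)$, for $k\le\ell+5$, are uniformly bounded. Hence (8) gives, for large $\lambda$,
$$\max_{\ell\le k\le\ell+5}\big|\Lambda_k(v_{g_2}+\lambda^{-\ell}v_{h_\lambda}+w_2)\big|\ge\tfrac12c_\ell\lambda-O(1)>0.$$
Thus $(g_1,g_2+\lambda^{-\ell}h_\lambda)\notin B(m,Q)$ for large $\lambda$. But $\lambda^{-\ell}h_\lambda\to0$ in $C^{\ell-2}$, and $\ell$ is arbitrary. So $B(m,Q)$ has empty interior. ∎

## 5. Proof of Theorem 1

Let $(g_1,g_2)\in\mathcal G$, and let $K$ be any defect. The set $\Gamma\setminus\Gamma^*$ is a closed submanifold of $\Gamma$ of codimension two. By general position, $\Gamma^*$ is connected and $H_1(\Gamma^*)\to H_1(\Gamma)$ is onto.

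Spanning is an open condition. By Proposition 9(b), there is a small continuous function $\tau>0$ on $\Gamma^*$ such that
$$W=\{p-s\nu(p):p\in\Gamma^*,\ 0<s<\tau(p)\}\subset R.$$
Thus **condition (i) of Proposition 8 holds for every defect.**

**Case (a).** Let $K$ be handle-free. By (2), $H_1(M)\to H_1(\overline\Omega)$ is an isomorphism. Loops in $\Gamma^*$ generate $H_1(\overline\Omega)$, and they can be pushed into $W$. So condition (ii) holds, and every handle-free defect is saturated. This proves (a).

**Case (b).** Suppose that $K'\not\subset K$, and let $E'$ be the edge of $K'$. By Lemma 6, $u_j'$ has no jump across the nonempty relatively open set $K'\setminus(K\cup E')$.

Solutions of an analytic elliptic equation with zero conormal derivative on an analytic hypersurface are analytic up to that hypersurface [19, §§6.6–6.7]. The jump of $u_j'$, defined locally up to sign, is therefore analytic on the connected manifold $K'\setminus E'$. So it vanishes identically.

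Since $\mathcal H^{n-1}(E')=0$, it follows that $u_j'\in H^1(\Omega)$. By (1), $u_j'=v_{g_j}$ up to a constant. Thus $K'$ has the same data as the empty defect, which is saturated. This is absurd. Hence $K'\subset K$, and $K=K'$ by symmetry.

**Optimality.** This is the observation of [10]. The zero current distinguishes nothing. For $g\not\equiv0$, straighten the field $A\nabla v_g$ by analytic coordinates near a point where it is nonzero. Any small disc in a coordinate hyperplane tangent to the field has potential $v_g$. All these discs have the same data. ∎

## 6. Arbitrary topology

By Proposition 8, we only need the fields to span along loops that generate $H_1(M)$. We obtain this from a uniform version of the Lax–Malgrange duality proof of Runge approximation.

**Lemma 10.** *Let $(g_j)$ have dense span in $\mathcal E$, and let $\varepsilon>0$. There is $N$ such that, for every defect with $\operatorname{dist}(K,\partial\Omega)>\varepsilon$, the vectors $\nabla u_1,\dots,\nabla u_N$ span $\mathbb R^n$ at every point of $M_\varepsilon(K)\cap\{d\ge\varepsilon\}$.*

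*Proof.* Otherwise there are defects $K_N$, points $x_N\in M_\varepsilon(K_N)\cap\{d\ge\varepsilon\}$ and unit vectors $\xi_N$ such that the potentials for $K_N$ satisfy
$$\xi_N\cdot\nabla u_j^N(x_N)=0\qquad(j\le N).$$
Along a subsequence, $x_N\to x\in\Omega$, $\xi_N\to\xi$, and $\overline{M_\varepsilon(K_N)}$ converges in Hausdorff distance to a connected compact set $T\supset\partial\Omega\cup\{x\}$. Let $O$ be the component containing $T$ of $\{y\in\overline\Omega:\operatorname{dist}(y,T)<\varepsilon/2\}$. For large $N$ it is disjoint from $K_N$.

By Cauchy–Kovalevskaya, there are a small ball $B$ centred at $x$, with $\overline B\subset O\cap\Omega$, and a solution $v$ of $Lv=0$ near $\overline B$ with $\nabla v(x)=\xi$. Interior estimates and the Riesz theorem give functions $q_N$, bounded in $H^1(B)$, such that
$$\xi_N\cdot\nabla w(x_N)=\int_BA\nabla q_N\cdot\nabla w\qquad\text{whenever }w\in H^1(B),\ Lw=0.$$
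Define $z_N\in V(\Omega\setminus K_N)$, with mean zero on $\partial\Omega$, by
$$\int_{\Omega\setminus K_N}A\nabla z_N\cdot\nabla w=\int_BA\nabla q_N\cdot\nabla w\qquad\text{for all }w\in V(\Omega\setminus K_N).\tag{9}$$
The energies of the $z_N$ are bounded. By Poincaré's inequality, a subsequence converges weakly to some $z$ in $H^1_{\rm loc}(O)$, up to $\partial\Omega$.

Taking $w=u_j^N$ in (9) gives $\int_{\partial\Omega}g_jz_N=0$ for $j\le N$. Hence $z$ is constant on $\Gamma$. Moreover, $\partial_Az=0$ on $\partial\Omega$, and $Lz=0$ on the connected set $(O\cap\Omega)\setminus\overline B$. By unique continuation, $z$ equals a constant $c$ on that set. So $z-c\in H_0^1(B)$.

Now take $w=\eta v$ in (9), where $\eta\in C_c^\infty(O\cap\Omega)$ equals $1$ on $B$ and is supported where $v$ is defined. We obtain
$$1=\lim\xi_N\cdot\nabla v(x_N)=\int_OA\nabla z\cdot\nabla(\eta v)=\int_BA\nabla(z-c)\cdot\nabla v=0,$$
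a contradiction. ∎

**Proof of Theorem 2.** Choose $\varepsilon<\delta/2$ smaller than the width of a tubular neighbourhood of $\partial\Omega$. Let $N(\delta)\ge2$ be given by Lemma 10, and let $K\in\mathcal K_\delta$.

Push the points with $d<\varepsilon$ along normals to depth $\varepsilon$. This deforms $M_\delta(K)$, within $\overline\Omega\setminus K$, into $M_\varepsilon(K)\cap\{d\ge\varepsilon\}$, which is contained in $R$. Since $M\hookrightarrow\overline\Omega\setminus K$ is a homotopy equivalence, condition (ii) of Proposition 8 holds. Condition (i) was proved in Section 5. So every member of $\mathcal K_\delta$ is saturated. ∎

**Proof of Corollary 3.** Let $K'\in\mathcal S$ have the same data as $K$. Since $K$ is saturated, $K'\subset K$.

The mod 2 intersection form of a compact connected surface with one boundary curve is nondegenerate, and the inclusion $K'\subset K$ preserves intersection numbers. Hence $H_1(K')\to H_1(K)$ is injective, and dually $H^1(K)\to H^1(K')$ is onto. By (2), $H_1(M)\to H_1(M')$ is onto.

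If $K$ is a disc, it follows that $K'$ is handle-free. If $K\in\mathcal K_\delta$, it follows that $K'\in\mathcal K_\delta$, because $M_\delta(K)\subset M_\delta(K')$. In either case $K'$ is saturated, so $K\subset K'$. ∎

## 7. Proof of Theorem 4

Denote the currents by $g_1,\dots,g_n$, in the stated order. Let $\mathcal N$ be the Neumann function of $\Omega$. For each of these currents put $v_g(x)=\langle g,\mathcal N(x,\cdot)\rangle$.

**The potentials.** Given $K$, take a smooth $\zeta$ equal to $1$ near $\partial\Omega$ and supported in a thin collar disjoint from $K$. Then $f=\Delta(\zeta v_g)$ belongs to $C_c^\infty(M)$ and has integral zero. The potential is $u=\zeta v_g+w$, where $w\in V(M)$ solves
$$\int_M\nabla w\cdot\nabla v=\int_Mfv\qquad\text{for all }v\in V(M).$$
Thus $u-v_g$ is smooth near $\partial\Omega$. Also $\int_M\nabla u\cdot\nabla v=0$ for every $v\in V(M)$ that vanishes near $\operatorname{supp}g$.

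Lemma 5 remains true for $g_1$ when $\chi$ vanishes near $P$. The only change is in the last test function. One uses $\eta\arctan u$, where $\eta$ is smooth, vanishes near $P$, and equals $1$ near $\operatorname{supp}\chi$. The proofs of Lemmas 6 and 7 and Proposition 8 then apply unchanged, with condition (i) imposed at $p=P$.

For handle-free $K$ we have $H_1(M)=0$, so condition (ii) is automatic. It remains to show that $\nabla u_1,\dots,\nabla u_n$ are independent at all points of $\Omega$ near $P$.

**Blow-up at $P$.** Use boundary normal coordinates $y$ centred at $P$, with $y_n=d$ and $\partial_{y_j}=\tau_j$ at $P$ for $j<n$. The classical estimates
$$|\partial_y^\alpha\partial_z^\beta\mathcal N(y,z)|\lesssim|y-z|^{2-n-|\alpha|-|\beta|}$$
hold up to the boundary [16]. They make the family $\varepsilon^{n-2}\mathcal N(\varepsilon y,\varepsilon z)$ precompact in $C^\infty_{\rm loc}$ off the diagonal. Every limit as $\varepsilon\to0$ is a decaying Neumann function of the half-space. This function is unique, and for $z_n=0$ it is a nonzero multiple of $|y-z|^{2-n}$.

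Consequently, for constants $c_j\ne0$,
$$\varepsilon^{n-1}u_j(\varepsilon y)\to c_j\frac{y_j}{|y|^n}\quad(j<n),\qquad\varepsilon^{n-2}u_n(\varepsilon y)\to c_n|y|^{2-n},$$
smoothly on $\{\frac12\le|y|\le2,\ y_n\ge0\}$. The Jacobian determinant of the limit is $c\,y_n|y|^{-n^2}$, where $c=(2-n)c_1\cdots c_n\neq0$.

Let $D_\varepsilon$ be the Jacobian determinant of the rescaled potentials. It vanishes on $\{y_n=0\}$, because all the normal derivatives vanish there. Convergence in $C^1$ therefore gives $D_\varepsilon/y_n\to c$ uniformly on $\{|y|=1,\ y_n>0\}$. So $R$ contains a half-ball $W=\{|y|<\varepsilon_0,\ y_n>0\}$. By Proposition 8, every handle-free defect is saturated. ∎
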